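\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\newcommand{\C}{\mathbb C}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\can}{\mathrm{can}}

\begin{document}
\title[Correlation in every Kodaira dimension]{Fibred powers and correlation for varieties of non-negative Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We extend the correlation theorems of Caporaso--Harris--Mazur, Hassett and Abramovich from fibres of general type to all fibres with a good minimal model, including Calabi--Yau and abelian varieties. The $m$-th fibred power of a family $f$ with general fibre $F$ dominates a variety of Kodaira dimension $m\kappa(F)+\Var(f)$ once $m$ exceeds a constant depending only on $\dim F$ and $\Var(f)$. We deduce a uniform converse to the Graber--Harris--Starr theorem, and we also treat products of different families.
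\end{abstract}
\maketitle

\section{Introduction}

By a fibration we mean a surjective morphism with connected fibres between smooth complex projective varieties. For every variety $Y$ let $\kappa(Y)$ denote the Kodaira dimension of a smooth projective model of $Y$. We call a projective variety good if it has terminal singularities and a semi-ample canonical divisor. Let $f:X\to B$ be a fibration whose general fibre $F$ has dimension $r>0$, and let $X^m_B$ be the component of its $m$-fold fibred power which dominates $B$. The variation $\Var(f)$ is the least transcendence degree over $\C$ of an algebraically closed subfield of $\overline{\C(B)}$ over which the geometric generic fibre is birationally defined.

Assume that the geometric generic fibre has a good minimal model. By Theorem 2.12 of \cite{HX} the map $f$ is birational to a projective family $(F_b)_{b\in U}$ of good varieties over a dense open set $U\subseteq B$. Fix any such family and a relatively ample line bundle on it, with numerical class $\theta_b$ on $F_b$. Let $W_m$ be the moduli variety of the tuples $(F_b,\theta_b,x_1,\ldots,x_m)$, where the $x_i$ are general points of $F_b$. It is defined up to birational equivalence (see Notation \ref{moduli}), its dimension is at least $(m-1)r$, and there is a dominant rational map $X_B^m\dashrightarrow W_m$. We prove the following
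\begin{thm}\label{main} For all $r\geq1$ and $v\geq0$ there is an integer $m(r,v)$ such that for every $f$ as above with $\dim F=r$ and $\Var(f)=v$, and for every $m\geq m(r,v)$, we have
\begin{equation}\label{formula}
\kappa(W_m)=m\kappa(F)+\Var(f).
\end{equation}
\end{thm}
Nothing is assumed about $B$, and the constant does not depend on the degree of the polarisation, on the topology of $F$, or on its symmetries. The theorem has the following two consequences.
\begin{cor}\label{converse} For every $n$ there is an integer $m(n)$ with the following property. Let $X\to B$ be any fibration with $\dim X\leq n$ and general fibre $F$. Assume that non-uniruled varieties of dimension at most $\dim F$ have good minimal models. Then for $m\geq m(n)$ the variety $X^m_B$ is rationally connected if and only if $B$ and $F$ are.
\end{cor}
\begin{cor}\label{quotient} Let a finite group $\Delta$ act faithfully on a good variety $F$ of dimension $r>0$, and diagonally on $F^m$. Then $\kappa(F^m/\Delta)=m\kappa(F)$ for every $m\geq m(r,0)$.
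\end{cor}
The assumption on minimal models is classical in dimension at most three. A proof in every dimension has recently been announced (see \cite{HJL}). Granting it, Theorem \ref{main} applies to all fibrations with non-uniruled fibres and Corollary \ref{converse} to all fibrations. We do not use that result.

When $F$ is of general type, (\ref{formula}) says that $W_m$ is of general type. With $m$ depending on the family, this correlation theorem was proved by Caporaso, Harris and Mazur \cite{CHM} for curves, by Hassett \cite{Ha} for surfaces, and by Abramovich \cite{Ab} in every dimension. These results say nothing about fibres of smaller Kodaira dimension, which are our main concern. For such fibres Kawamata \cite{Ka} proved that
$$\kappa(X)\geq\kappa(F)+\Var(f),$$
but only when $\kappa(B)\geq0$, and this hypothesis cannot be dropped. Theorem \ref{main} shows that a bounded number of marked points is a substitute for it. For the universal elliptic curve $W_m$ is $M_{1,m}$, and (\ref{formula}) holds exactly for $m\geq12$ (see \cite{BF}). The constant must depend on $v$, because the moduli variety of $m$-pointed hyperelliptic curves of genus $g$ is unirational for $m\leq2g+3$. Our constants are not effective.

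One may also take the fibre product of different families. Here the automorphisms of the fibres are a genuine obstruction. For $f$ as above let $G(f)$ be the automorphism group of the geometric generic member of the family $(F_b,\theta_b)$.
\begin{thm}\label{mixed} For every $n$ there is an integer $m'(n)$ with the following property. Let $f_i:X_i\to B$, for $1\leq i\leq m$, be fibrations as in Theorem \ref{main} such that $\dim X_i\leq n$ and $G(f_i)$ is trivial. If $m\geq m'(n)$, then the main component of $X_1\times_B\cdots\times_BX_m$ is not rationally connected. On the other hand, for every $m$ there are $m$ families of curves of genus at least two over $\mathbb P^1$ whose fibre product is rational.
\end{thm}
The varieties $W_m$ are modelled on the pointed birational moduli used in \cite{Ab}, which go back to Koll\'ar \cite{Ko}. Two general points rigidify a fibre, so $W_m$ is a fibred power of $h:W_3\to W_2$. Let $K_h$ be the canonical class of the foliation defined by $h$. We first show that $K_{W_3}+lK_h$ is effective for some uncontrolled $l$. In the directions where the fibres vary this follows from the Hodge-theoretic positivity theorems of Kawamata and Viehweg. In the other directions we use an equivariant computation with pluricanonical forms, in the spirit of the Reid--Tai criterion and of the treatment of finite quotients in \cite{CHM}. Then we bound $l$ with a theorem from the recent preprint of Cascini, Liu, Spicer and Svaldi \cite{CLSS}. This is the only source of uniformity in our proof. For stable families of maximal variation they already deduced from it that $K_X+lK_{X/B}$ is big for a bounded $l$ (Theorem A of \cite{CLSS}).
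\begin{cont} In the second section we construct the varieties $W_m$ and describe their fibres over $W_0$. In the third section we compare the classes $K_h$ of various fibrations and prove their positivity. In the fourth section we make these estimates uniform and prove the results stated above.
\end{cont}

\section{Moduli of pointed fibres}

\begin{notn} For a good variety $F$ let $F\to F^{\can}$ be the morphism onto its canonical model. Given an ample numerical class $\theta$ on $F$, let $G=\Aut(F,\theta)$. The graphs of the isomorphisms preserving numerical polarisations have a fixed Hilbert polynomial. Hence these isomorphisms form a scheme of finite type, also in families. In particular $G$ is an algebraic group. The next lemma holds over every algebraically closed field of characteristic zero.
\end{notn}
\begin{lemma}\label{slice} The identity component $G^0$ is an abelian variety, and it acts trivially on $F^{\can}$. The group $G$ acts freely on a dense open subset of $F^2$. There are a finite subgroup $\Gamma\subseteq G$ and a $\Gamma$-stable good subvariety $F_0\subseteq F$ such that
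$$F\cong G\times^{\Gamma}F_0\quad\text{and}\quad K_{F_0}=K_F|_{F_0}.$$
\end{lemma}
\begin{proof} As $F$ is not uniruled, $G$ contains neither $\mathbb G_a$ nor $\mathbb G_m$. So $G^0$ is an abelian variety by Chevalley's theorem. It therefore acts trivially on the spaces of pluricanonical forms.

The variety $F$ has rational singularities, so it has a $G$-equivariant morphism to a torsor under its Albanese variety $A$. By the Nishi--Matsumura theorem \cite{Mat} the group $G^0$ acts on this torsor through a homomorphism $G^0\to A$ with finite kernel. The action of $G$ on the group $A$ factors through the finite group $G/G^0$, so the image of $G^0$ has a $G$-stable complement up to isogeny. Dividing by this complement we get an equivariant morphism $F\to G/\Gamma_1$ with $\Gamma_1$ finite. Let $F_1$ be its fibre over the base point. Then $F\cong G\times^{\Gamma_1}F_1$ and $G\times F_1\to F$ is \'etale. Hence $F_1$ is terminal and $K_{F_1}=K_F|_{F_1}$. Because $F$ is connected, $\Gamma_1$ permutes the components of $F_1$ transitively. Let $F_0$ be one of them and let $\Gamma$ be its stabiliser.

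The map to $G/\Gamma_1$ shows that every point of $F$ has a finite stabiliser. This stabiliser acts freely on a dense open subset of $F$, which gives the claim about $F^2$.
\end{proof}
In particular $F^m/G$ is birational to $(F_0\times F^{m-1})/\Gamma$ for $m\geq1$, and $F_0$ maps onto $F^{\can}$.
\begin{notn}\label{moduli} Return to the family of the introduction. Let $\Omega$ be an algebraically closed field of uncountable transcendence degree over $\C$. Let $b\in U(\Omega)$ be a generic point and let $x_1,x_2,\ldots\in F_b(\Omega)$ be independent generic points over $\C(b)$. Isomorphism of pointed polarised fibres is a constructible equivalence relation, so its classes are the fibres of a constructible map (elimination of imaginaries, see Section 3.2 of \cite{Mar}). The value of this map at $(b,x_1,\ldots,x_m)$ generates a field
$$k_m\subseteq\C(b,x_1,\ldots,x_m)=\C(X^m_B).$$
An element $\sigma\in\Aut(\Omega/\C)$ fixes $k_m$ pointwise if and only if $(F_b,\theta_b,x_1,\ldots,x_m)$ is isomorphic to its conjugate under $\sigma$.

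We let $W_m$ be a variety with function field $k_m$, and put $T=W_0$. In the same way let $S$ be the moduli variety of the triples $(F_b,\theta_b,z)$ with $z\in F_b^{\can}$. We choose $S$ and $T$ smooth and projective, with a morphism $S\to T$. The symmetric group acts birationally on $W_m$. There are dominant rational maps between the $W_m$ which forget points, and maps $g_i:W_m\dashrightarrow S$ which retain only the image of $x_i$ in $F_b^{\can}$.
\end{notn}
\begin{lemma}\label{fibres} The following holds.
\begin{enumerate}
\item[$(i)$] For $j\leq m$ the field $k_j$ is algebraically closed in $k_m$.
\item[$(ii)$] The pair $(F_b,\theta_b)$ is isomorphic to a member $(F',\theta')$ of the family defined over $\overline k_0$. The geometric generic fibre of $W_m\dashrightarrow T$ is birational to $F'^m/G$, where $G=\Aut(F',\theta')$, and that of $S\to T$ is birational to $F'^{\can}/G$. These identifications respect the maps above.
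\item[$(iii)$] We have $\dim T=\Var(f)$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $u\in k_m$ be algebraic over $k_j$. It lies in $L_j=\C(b,x_1,\ldots,x_j)$, because $\C(X_B^m)$ is a regular extension of $L_j$. Let $\sigma$ fix $k_j$, and let $\iota$ be an isomorphism from $(F_b,\theta_b,x_1,\ldots,x_j)$ to its conjugate. Moving $x_{j+1},\ldots,x_m$ by an automorphism over $L_j$, we may assume that they are generic over a field of definition of $\iota$ containing $L_j$ and $\sigma(L_j)$. Then there is a $\sigma'$ which agrees with $\sigma$ on $L_j$ and sends $x_i$ to $\iota(x_i)$ for $j<i\leq m$. It fixes $k_m$, so $\sigma(u)=u$. This proves $(i)$, and the same argument applies to $S\to T$.

The set of points $b'\in U(\Omega)$ with $(F_{b'},\theta_{b'})\cong(F_b,\theta_b)$ is constructible and invariant under $\Aut(\Omega/k_0)$. So it has a point over $\overline k_0$, which gives $(F',\theta')$. Choose an isomorphism $\iota:F_b\to F'$ of polarised varieties over $\overline{\C(b)}$. The point $(\iota x_1,\ldots,\iota x_m)$ of $F'^m$ is generic over $\overline k_0$. An automorphism of $\Omega$ over $\overline k_0$ fixes $k_m$ exactly when it preserves the $G$-orbit of this point. Hence $\overline k_0k_m=\overline k_0(F'^m)^G$ by Rosenlicht's theorem. The case of $S$ is the same, so $(ii)$ holds.

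By $(ii)$ we have $\Var(f)\leq\dim T$. For the converse we note that a birational class contains only countably many numerically polarised good varieties. Indeed birational good varieties are isomorphic in codimension one, so each of them is the Proj of the section ring of a Weil divisor on a fixed one. There are countably many Weil divisors up to algebraic equivalence. On a variety with rational singularities algebraically equivalent Weil divisors differ by a numerically trivial Cartier divisor, so they give the same polarised model. Now let $F_b$ be birationally defined over an algebraically closed field $L$. Its conjugates under $\Aut(\Omega/L)$ are birational to each other, so every element of $k_0$ has a countable orbit under this group. Therefore $k_0\subseteq L$.
\end{proof}
It follows that $\dim W_m=\Var(f)+mr-\dim G$ for $m\geq1$.

\section{The canonical class along the fibres}

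\begin{defn} For $\mathbb Q$-divisors we write $D\succeq D'$ if $D-D'$ is $\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor. The letter $\epsilon$ denotes a positive rational number which may depend on all the data and may change from line to line.

For a fibration $h:Z\to W$ let $T_h\subseteq T_Z$ be the sheaf of vector fields which annihilate $\C(W)$, and let $K_h=-c_1(T_h)$. These vector fields are tangent to every prime divisor which does not dominate $W$, since such a divisor occurs in the divisor of an element of $\C(W)$.

We say that $h$ is toroidal if there is a simple normal crossings divisor $D_W$ on $W$ such that $D=h^{-1}(D_W)_{\mathrm{red}}$ has simple normal crossings and
$$\Omega_h=\Omega^1_Z(\log D)/h^*\Omega^1_W(\log D_W)$$
is locally free. In this case $T_h$ is the dual of $\Omega_h$, and
\begin{equation}\label{log}
K_h=K_Z+D-h^*(K_W+D_W).
\end{equation}
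By Theorem 2.1 of \cite{AK} every fibration becomes toroidal after birational modifications of its source and its target. (We discard the components of the toroidal boundary which dominate $W$.)
\end{defn}
\begin{lemma}\label{pull} Let $h:Z\to W$ be a fibration and let $\phi:Y\to Z$ be a surjective morphism from a smooth projective variety.
\begin{enumerate}
\item[$(i)$] Assume that $h$ is toroidal. Then $d\phi$ maps every local vector field annihilating $\C(W)$ into $\phi^*T_h$. In particular, if $h':Y\to W'$ is a fibration whose general fibres are mapped generically finitely onto fibres of $h$, then the determinant of $d\phi$ defines an effective divisor in the class $K_{h'}-\phi^*K_h$.
\item[$(ii)$] Assume that $h':Y\to W'$ is birational to the base change of $h$ by a finite extension of $\C(W)$, and that $\phi$ is the projection. Then $d\phi$ identifies $T_{h'}$ with $\phi^*T_h$ at the generic point of every prime divisor not contracted by $\phi$. In particular $\phi_*K_{h'}=\deg(\phi)K_h$.
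\end{enumerate}
\end{lemma}
\begin{proof} In $(i)$ the sheaf $T_h$ is locally free, so it is enough to work at the generic point of a prime divisor $E\subset Y$. If $E$ dominates $W$, this point maps into the smooth locus of $h$ and the claim is clear. Otherwise the vector field is tangent to $E$, so it takes regular values on the pull-backs of all logarithmic forms. Hence it defines a section of $\phi^*\Omega_h^\vee$.

In $(ii)$ let $E=\phi(E')$ with $E'$ not contracted. At the generic point of $E$ the sheaf $T_h$ is a subbundle of $T_Z$, so $T_{h'}$ maps into $\phi^*T_h$. If $E$ dominates $W$, then $\phi$ is \'etale at the generic point of $E'$. Otherwise the sections of $T_h$ are tangent to $E$. In both cases they lift to vector fields which are regular at the generic point of $E'$. The lifts annihilate $\C(W')$, as this field is algebraic over $\C(W)$.
\end{proof}
Applying $(i)$ to birational $\phi$ we see that the foliation of a toroidal fibration has canonical, and hence log canonical, singularities.
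\begin{lemma}\label{power} Let $h:Z\to W$ be toroidal and let $Y$ be a smooth projective model of $Z^M_W$ with projections $p_i:Y\to Z$. Then
$$MK_Y\succeq\sum_{i=1}^Mp_i^*\big(K_Z+(M-1)K_h\big).$$
\end{lemma}
\begin{proof} Fix $j$. The exterior product gives a non-zero rational map
$$p_j^*\omega_Z\otimes\bigotimes_{i\neq j}p_i^*\det\Omega_h\dashrightarrow\omega_Y.$$
It does not depend on how sections of $\det\Omega_h$ are lifted to logarithmic forms, because the first factor is killed by every one-form coming from $W$. Let $E\subset Y$ be a prime divisor. If $E$ does not map into $D_W$, then all the forms involved are regular along $E$. If it does, then a product of pull-backs of logarithmic forms has at most a simple pole along $E$. A generator of $\omega_Z$ is a logarithmic form multiplied by an equation of $D$, and this equation vanishes on $E$. So the map is regular, and
$$K_Y\succeq p_j^*K_Z+\sum_{i\neq j}p_i^*K_h.$$
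The claim follows by summing over $j$.
\end{proof}
The next result also holds over every algebraically closed field of characteristic zero.
\begin{prop}\label{isotrivial} Let a finite group $\Gamma$ act faithfully on two smooth projective varieties $V$ and $P$ of non-negative Kodaira dimension. Let $h:Q\to Q_0$ be a fibration birational to $(V\times P)/\Gamma\to V/\Gamma$. Then
$$K_Q+|\Gamma|K_h\succeq0.$$
\end{prop}
\begin{proof} For a suitable $k$ there are non-zero $\Gamma$-invariant $k$-canonical forms $\alpha$ on $V$ and $\beta$ on $P$. Their product descends to a rational section $\eta$ of $kK_Q$, and $\beta$ descends to a rational section $\tau$ of $kK_h$. We show that $\eta\tau^{|\Gamma|}$ is regular.

Let $Y\to V\times P$ be a smooth equivariant modification with a morphism $\phi:Y\to Q$, and let $h':Y\to V$ and $p:Y\to P$ be the projections. Let $E\subset Q$ be a prime divisor and let $E'\subset Y$ be a prime divisor dominating it, with ramification index $e$. Since $\phi^*\eta$ is a regular pluricanonical form, we have
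\begin{equation}\label{eta}
\operatorname{ord}_E(\eta)\geq-k(e-1)/e.
\end{equation}
Let $\Theta$ be the divisor of the determinant of $dp:T_{h'}\to p^*T_P$. By Lemma \ref{pull}$(ii)$ we have
\begin{equation}\label{tau}
e\cdot\operatorname{ord}_E(\tau)\geq k\cdot\operatorname{ord}_{E'}(\Theta)\geq0.
\end{equation}
This settles the case $e=1$.

Assume that $e>1$. Let $\gamma$ generate the inertia group of $E'$ and let $y\in E'$ be a general point. Then $\gamma$ fixes $y$, and it acts trivially on the fibre of $T_{h'}=\phi^*T_h$ at $y$. It acts non-trivially on the tangent space of $P$ at $p(y)$, because it is a non-trivial automorphism of $P$ of finite order. As $dp$ is equivariant, it is not surjective at $y$. So $\operatorname{ord}_E(\tau)\geq k/e$ by (\ref{tau}). The claim follows from (\ref{eta}), since $e\leq|\Gamma|$.
\end{proof}
\begin{notn}\label{rigid} Let $f$ be as in Theorem \ref{main}. Let $j=2$; when $G$ is trivial we also allow $j=0$. In both cases $G$ acts generically freely on $F'^j$. By Lemma \ref{fibres}$(i)$ we may choose a toroidal fibration
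$$h:Z\longrightarrow W$$
birational to $W_{j+1}\dashrightarrow W_j$, such that $W\to T$ and $g=g_{j+1}:Z\to S$ are morphisms. By Lemma \ref{fibres}$(ii)$ the geometric generic fibre of $h$ is birational to the base change of $F'$, compatibly with the maps to $S$. Let $H$ be an ample divisor on $S$.
\end{notn}
\begin{prop}\label{positive} We have $K_h\succeq\epsilon g^*H$.
\end{prop}
\begin{proof} The variety $F'$ is defined over a finite extension of $\C(T)$. By Theorem 0.3 of \cite{AK} there are a smooth alteration $T'$ of $T$ and a weakly semistable family $\psi_0:\mathcal X_0\to T'$ whose geometric generic fibre is birational to $F'$. The map $\psi_0$ is flat and toroidal in the sense of \cite{AK}, its fibres are reduced, and $\mathcal X_0$ has rational Gorenstein singularities. By Lemma \ref{fibres}$(iii)$ its variation is $\dim T'$.

Let $A$ be ample on $T'$. By Theorem 1.1 of \cite{Ka} the determinant of $\psi_{0*}\omega^{k}_{\mathcal X_0/T'}$ is big for some $k$. By Theorem 3.5 of \cite{Vi} there are then $k,a>0$ such that the reflexive hull of
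$$\operatorname{Sym}^a(\psi_{0*}\omega^k_{\mathcal X_0/T'})\otimes\mathcal O(-A)$$
is non-zero and generically generated by global sections. We get a non-zero section of $akK_{\mathcal X_0/T'}-\psi_0^*A$ over the complement of a subset of codimension two in $T'$. It extends to $\mathcal X_0$, because $\psi_0$ is flat and $\mathcal X_0$ is normal.

The pull-back of the boundary of $T'$ is reduced, and forms a log canonical pair with $\mathcal X_0$. So on a toroidal resolution of $\mathcal X_0$ the class (\ref{log}) is at least the pull-back of $K_{\mathcal X_0/T'}$. By Lemma \ref{pull}$(i)$ this remains true on higher models. We thus obtain a toroidal fibration $\psi:\mathcal X\to T''$ birational to $\psi_0$, with a morphism $g':\mathcal X\to S$, such that $K_\psi\succeq\epsilon\psi^*A''$ for a big divisor $A''$ on $T''$.

On the generic fibre of $\psi$ the map $g'$ factors rationally through the canonical model. Hence $K_\psi-\epsilon g'^*H\succeq0$ on that fibre, and so $K_\psi-\epsilon g'^*H+N\psi^*A''\succeq0$ on $\mathcal X$ for some $N$. Together with the previous inequality this gives
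$$K_\psi\succeq\epsilon g'^*H.$$

After a finite extension of $\C(W)$ the fibration $h$ becomes birational to a base change of $\psi$. Let $h':Y\to W'$ be a model of this common base change, with morphisms $\phi:Y\to Z$ and $\phi':Y\to\mathcal X$. Then $g\phi=g'\phi'$, so by Lemma \ref{pull}$(i)$ we have
$$K_{h'}\succeq\phi'^*K_\psi\succeq\epsilon\phi^*g^*H.$$
Now apply $\phi_*$ and Lemma \ref{pull}$(ii)$.
\end{proof}

\section{Uniform thresholds and Kodaira dimension}

We use the following result, which is Theorem 2.6 of \cite{CLSS}.
\begin{thm}[Cascini--Liu--Spicer--Svaldi]\label{acc} For every $d$ there is a set $I_d\subset[0,1]$ satisfying the ascending chain condition with the following property. If $\mathcal F$ is a log canonical algebraically integrable foliation on a log canonical projective variety $Z$ of dimension $d$, and $K_{\mathcal F}$ is pseudo-effective, then
$$\inf\{t\geq0\mid tK_{\mathcal F}+(1-t)K_Z\text{ is pseudo-effective}\}\in I_d.$$
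\end{thm}
This threshold can be equal to one, as it is for a product of $\mathbb P^1$ with an elliptic curve, fibred over $\mathbb P^1$. The results of the previous section exclude this for the fibration $h$.
\begin{prop}\label{uniform} For every $d$ there is a positive integer $l(d)$ such that, in the situation of Notation \ref{rigid}, the class $K_Z+lK_h$ is pseudo-effective whenever $\dim Z\leq d$ and $l\geq l(d)$.
\end{prop}
\begin{proof} Let $\Gamma$ and $F'_0$ be given by Lemma \ref{slice} for $(F',\theta')$. Over the geometric generic point of $T$ the fibration $h$ is birational to $(V\times P)/\Gamma\to V/\Gamma$. Here $P$ is an equivariant resolution of $F'$, and $V$ is an equivariant resolution of $F'_0\times F'$ if $j=2$, and a point if $j=0$. By Proposition \ref{isotrivial} a multiple of $K_Z+|\Gamma|K_h$ has a non-zero section on the generic fibre of $Z\to T$. So this class becomes effective after adding the pull-back of an ample divisor on $T$. The map $Z\to T$ factors through $g$, so Proposition \ref{positive} gives
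$$K_Z+l_0K_h\succeq0$$
for some $l_0$.

The foliation $T_h$ is log canonical by Lemma \ref{pull}, and $K_h$ is pseudo-effective by Proposition \ref{positive}. Its threshold therefore lies in $I_{\dim Z}\cap[0,1)$. By the ascending chain condition it is at most a number $t_d<1$ depending only on $d$. Any positive integer $l(d)\geq t_d/(1-t_d)$ has the required property.
\end{proof}
We will pass from pseudo-effectivity to sections by the following standard argument.
\begin{lemma}\label{sections} Let $Y$ be a smooth projective variety and let $\pi:Y\to R$ be a surjective morphism with connected fibres onto a normal projective variety. Assume that the very general fibre has numerical Kodaira dimension zero, and that $K_Y-\pi^*A$ is pseudo-effective for an ample $\mathbb Q$-divisor $A$. Then $\kappa(Y)=\dim R$.
\end{lemma}
\begin{proof} A variety of numerical Kodaira dimension zero has a good minimal model, whose canonical class is torsion (see \cite{Go}). By Theorem 2.12 of \cite{HX} the variety $Y$ then has a good minimal model $Y'$ over $R$. So there are a morphism $\pi':Y'\to R'$ with connected fibres, a birational morphism $\rho:R'\to R$ and a $\mathbb Q$-Cartier divisor $L$ on $R'$ with $K_{Y'}\sim_{\mathbb Q}\pi'^*L$. Pushing $K_Y-\pi^*A$ forward to $Y'$ we see that $\pi'^*(L-\rho^*A)$ is pseudo-effective. Hence so is $L-\rho^*A$. Thus $L$ is big, and $\kappa(Y)=\dim R'$.
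\end{proof}
\begin{proof}[Proof of Theorem \ref{main}] Use Notation \ref{rigid} with $j=2$, so that $\dim Z\leq v+3r$. Put $m(r,v)=l(v+3r)+4$ and let $m\geq m(r,v)$. For $3\leq i\leq m$ let $p_i:W_m\dashrightarrow Z$ retain $x_1,x_2$ and $x_i$. Since $G$ acts generically freely on $F'^2$, Lemma \ref{fibres} shows that these maps identify $W_m$ birationally with $Z_W^{m-2}$.

Choose a smooth projective model $Y$ of $W_m$ on which the symmetric group acts regularly and on which the $p_i$ and $g_i$ are morphisms. By Lemma \ref{power} and Proposition \ref{positive} we have
$$(m-2)K_Y\succeq\sum_{i=3}^mp_i^*\big(K_Z+(m-4)K_h\big)+\epsilon\sum_{i=3}^mg_i^*H.$$
The first sum is pseudo-effective by Proposition \ref{uniform}. Averaging over the symmetric group we get that
\begin{equation}\label{psef}
K_Y-\epsilon\sum_{i=1}^mg_i^*H\quad\text{is pseudo-effective.}
\end{equation}

Let $\pi:Y\to R$ be the Stein factorisation of $(g_1,\ldots,g_m):Y\to S^m$. The geometric generic fibre of $Y$ over $T$ is birational to $N/\Gamma$, where $N=F'_0\times F'^{m-1}$. On $N$ the map to $S^m$ is the surjection $N\to(F'^{\can})^m$, followed by a generically finite rational map. By Lemma \ref{fibres}$(iii)$ we get
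$$\dim R=m\kappa(F)+\Var(f).$$

By Lemma \ref{slice} the variety $N$ is terminal and $K_N$ is pulled back from $(F'^{\can})^m$. So a very general fibre of $\pi$ is dominated, by a generically finite rational map, by a terminal variety with torsion canonical class. Its numerical Kodaira dimension is therefore at most zero. Its canonical class is pseudo-effective by (\ref{psef}), so this dimension is zero. The theorem now follows from (\ref{psef}) and Lemma \ref{sections}.
\end{proof}
\begin{proof}[Proof of Corollary \ref{converse}] Let $m(n)$ be the maximum of $m(r,v)$ for $r+v\leq n$. If $B$ and $F$ are rationally connected, then so is $X_B^m$ by \cite{GHS}. Conversely, if $X_B^m$ is rationally connected, then so is $B$. Let $X'\to B$ be a model of the relative maximal rationally connected quotient of $X$. Its general fibre is not uniruled by \cite{GHS}. If this fibre had positive dimension, then by Theorem \ref{main} the variety $X'^m_B$, and hence $X_B^m$, would dominate a variety of positive dimension and non-negative Kodaira dimension. This is impossible.
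\end{proof}
\begin{proof}[Proof of Corollary \ref{quotient}] Apply Theorem \ref{main} with $B$ a point and with a $\Delta$-invariant polarisation on $F$. Then $\Delta\subseteq G$ and $W_m=F^m/G$. The general fibre of $F^m/\Delta\dashrightarrow W_m$ is $\Delta\backslash G$, a union of abelian varieties. Kodaira dimension is subadditive for fibres with good minimal models \cite{Ka}, so
$$m\kappa(F)=\kappa(W_m)\leq\kappa(F^m/\Delta)\leq\kappa(F^m)=m\kappa(F).\qedhere$$
\end{proof}
\begin{proof}[Proof of Theorem \ref{mixed}] Let $l=l(n)$ and $m'(n)=n^2l+n$. Let $h_i:Z_i\to T_i$ be the fibration attached to $f_i$ in Notation \ref{rigid} with $j=0$. Then $\dim Z_i\leq n$. Let $Y$ be a smooth projective model of the main component of the fibre product, with morphisms $p_i:Y\to Z_i$. Suppose that $Y$ is rationally connected, and let $c:\mathbb P^1\to Y$ be a general member of a family of very free curves. We may assume that it avoids any given closed subset of codimension two.

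The bundle $E_i=c^*p_i^*T_{Z_i}$ receives a generically surjective map from the ample bundle $c^*T_Y$, so it is ample. Put $d_i=\deg c^*p_i^*K_{h_i}$. By Proposition \ref{uniform} we have
$$0<\deg E_i\leq ld_i.$$
Order the indices so that $d_1\leq\cdots\leq d_m$. The transcendence degree of the compositum $\C(T_1)\cdots\C(T_i)\subseteq\C(B)$ increases for at most $n-1$ values of $i$. So there is a set $J$ of more than $nl$ consecutive indices at which it does not increase. Let $I$ be the set of indices preceding $J$ at which it does. For every $k\in J$ the field $\C(T_k)$ is algebraic over the compositum of the $\C(T_i)$ with $i\in I$.

Let $E$ be the image of $c^*T_Y$ in $\bigoplus_{i\in I\cup J}E_i$; it has positive degree. Let $E'$ and $E''$ be the kernel and the image of its projection to $\bigoplus_{i\in I}E_i$. As the $E_i$ are ample, we have $\deg E''\leq l\sum_{i\in I}d_i$.

The vector fields on $Y$ which are killed by $dp_i$ for all $i\in I$ form a subbundle of $T_Y$ along $c$, and $E'$ is its image. These vector fields annihilate $\C(T_k)$ for $k\in J$. So by Lemma \ref{pull}$(i)$ we have
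$$E'\subseteq\bigoplus_{k\in J}c^*p_k^*T_{h_k}.$$
The two sides have the same rank, since the points in the fibres of the $f_k$ can be moved independently. Hence $\deg E'\leq-\sum_{k\in J}d_k$, and
$$0<\deg E\leq l\sum_{i\in I}d_i-\sum_{k\in J}d_k<0.$$
This contradiction proves the first claim.

For the second, let $q_1,\ldots,q_m\geq5$ be distinct primes. Consider over the $t$-line the curves
$$t\,y_i^{q_i}=x_i(x_i-1),$$
of genus $(q_i-1)/2$. Over the field $\C(x_1,\ldots,x_m)$ these equations together define a torsor under the group $\{t\,y_i^{q_i}=1\text{ for all }i\}\subset\mathbb G_m^{m+1}$. This group is isomorphic to $\mathbb G_m$, because the $q_i$ are pairwise coprime. By Hilbert's Theorem 90 the torsor is trivial, so the fibre product is rational.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} D. Abramovich, \emph{A high fibered power of a family of varieties of general type dominates a variety of general type}, Invent. Math. \textbf{128} (1997), 481--494.
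\bibitem{AK} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.
\bibitem{BF} G. Bini and C. Fontanari, \emph{Moduli of curves and spin structures via algebraic geometry}, Trans. Amer. Math. Soc. \textbf{358} (2006), 3207--3217.
\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35; corrections in arXiv:2012.14461.
\bibitem{CLSS} P. Cascini, J. Liu, C. Spicer and R. Svaldi, \emph{Birational boundedness of stable families}, arXiv:2604.24106 (2026).
\bibitem{Go} Y. Gongyo, \emph{On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero}, Math. Res. Lett. \textbf{18} (2011), 991--1000.
\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.
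\bibitem{HX} C. Hacon and C. Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013), 161--195.
\bibitem{Ha} B. Hassett, \emph{Correlation for surfaces of general type}, Duke Math. J. \textbf{85} (1996), 95--107.
\bibitem{HJL} Hu, Ji and Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116 (2026).
\bibitem{Ka} Y. Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. \textbf{363} (1985), 1--46.
\bibitem{Ko} J. Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10} (1987), 361--398.
\bibitem{Mar} D. Marker, \emph{Model theory: an introduction}, Graduate Texts in Mathematics \textbf{217}, Springer, 2002.
\bibitem{Mat} H. Matsumura, \emph{On algebraic groups of birational transformations}, Atti Accad. Naz. Lincei Rend. \textbf{34} (1963), 151--155.
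\bibitem{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension II}, Classification of algebraic and analytic manifolds, Progr. Math. \textbf{39} (1983), 567--589.
\end{thebibliography}
\end{document}
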